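\documentclass[11pt]{article}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.0in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cd}{{\cal D}}
\newcommand{\ch}{{\cal H}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\opt}{{\mathrm{opt}}}
\newcommand{\KL}{{\mathrm{KL}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}

\title{A PTAS for Agnostically Learning Functions of Halfspaces\\ under Smooth Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

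\begin{abstract}
We give a PTAS for agnostically learning Boolean functions of $k$ halfspaces under every distribution whose density, relative to a reference measure, is at most $1/\sigma$. For fixed $k$ and $\mu>0$, the algorithm reaches error $(1+\mu)\opt+\epsilon$ in time $\poly\left(d,\frac1\sigma,\frac1\epsilon\right)$. The reference measure can be the uniform distribution on $\{\pm1\}^d$, the Gaussian, or a high temperature Ising model. Apart from the density bound, the input distribution is unknown and arbitrary. For a Gaussian reference, the best previous running time was quasi-polynomial in $\frac{1}{\sigma\epsilon}$ \cite{DIKM}. On the cube, the best previous polynomial time guarantee was $\opt^{\Omega(1)}+\epsilon$, for one halfspace under the uniform distribution itself \cite{CKSV}. The algorithm combines a semidefinite relaxation of optimal transport with a localization procedure of constant depth.
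\end{abstract}

\section{Introduction}

A halfspace is a function $\sign(w\cdot x-\theta)$ on $\R^d$. Let $\ch_k$ be the class of functions $F(f_1,\ldots,f_k)$, where the $f_l$ are halfspaces and $F:\{\pm1\}^k\to\{\pm1\}$ is arbitrary. An agnostic learner receives examples from a distribution $\cd$ on $\R^d\times\{\pm1\}$. Its goal is a classifier $h$, of any form, whose error $\Err_\cd(h)=\Pr_{(x,y)\sim\cd}(h(x)\ne y)$ is close to $\opt=\inf_{f\in\ch_k}\Err_\cd(f)$. A {\em PTAS} achieves error $(1+\mu)\opt+\epsilon$ in polynomial time, for each fixed $\mu>0$.

Some assumption on the marginal distribution of $x$ is needed. Without one, constant factor approximation is believed to be hard already for $k=1$ \cite{Dan16}, and no polynomial time algorithm is known for $k=2$ even when $\opt=0$ \cite{APS}. Daniely \cite{Dan15} gave a PTAS for one homogeneous halfspace under the uniform distribution on the sphere. He asked about other distributions, among them the cube, product and permutation-invariant distributions, and about intersections and functions of halfspaces.

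The known polynomial time algorithms rely on the shape of the marginal: symmetry, log-concavity or independence. We show that a bound on its density is enough. The distribution may be confined to a thin slab, to a code, or to any other set of inverse polynomial measure.

\begin{theorem}[main]\label{thm:main}
Fix $k$ and $\mu>0$. Let $U$ be the uniform distribution on $\{\pm1\}^d$, the standard Gaussian, or a high temperature Ising model. There is an algorithm that learns $\ch_k$ to error $(1+\mu)\opt+\epsilon$ in time $\poly\left(d,\frac1\sigma,\frac1\epsilon\right)$, whenever the marginal of $\cd$ has density at most $1/\sigma$ with respect to $U$.
\end{theorem}

Theorem \ref{thm:detailed} allows more reference measures and a weaker notion of smoothness. The algorithm uses $U$ only through unlabeled samples.

{\bf Distributions on the cube:} Theorem \ref{thm:main} is a PTAS for {\em every} distribution on $\{\pm1\}^d$ of min-entropy $d-O(\log d)$. To our knowledge, polynomial time learning in this setting is new even for the intersection of two halfspaces with no noise. Taking $\sigma=1$ gives a PTAS for product distributions whose biases lie in $[c,1-c]$, and for high temperature Ising models with unknown parameters.

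Permutation-invariant distributions are covered too, provided that the fraction of ones lies in $[c,1-c]$. Given the number $n$ of ones, such a distribution is uniform on a slice, and so has density at most $d+1$ relative to the product measure of bias $n/d$. We learn separately on each slice of mass $\Omega(\epsilon/d)$. The optimal errors of the slices average to at most $\opt$.

{\bf Dependence on the parameters:} Under standard assumptions, $\mu$ cannot be taken to be $0$ and the exponent must grow with $1/\mu$ (see section \ref{sec:related}). The value $\sigma=2^{-d}$ allows all distributions on the cube. So, under the assumption of \cite{Dan16}, the dependence on $1/\sigma$ cannot be made polylogarithmic. Our exponent is a large function of $k$ and $\mu$, and we do not try to optimize it.

{\bf Open questions:} Our learner is improper. It does not cover product distributions with biases that tend to $0$, or polynomial threshold functions. We also do not know whether the exponent of $1/\sigma$ can be made independent of $\mu$.

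\subsection{Components of the Algorithm, the PTAS, and an Outline of the Proof}

The algorithm has three parts. {\em Localization} reduces a halfspace to a large margin problem. A {\em transport} program supplies features that solve large margin problems. {\em Boosting} turns the resulting weak learner into a PTAS. We describe the first two parts and then state the algorithm. Sections \ref{sec:proof}--\ref{sec:local} contain the proofs.

\subsubsection{Preliminaries}

{\bf Reference measures.} We use four properties of $U$.

\begin{definition}\label{def:tame}
A distribution $U$ on $\R^d$ is {\em $\kappa$-tame}, where $\kappa\ge1$, if the following hold.
\begin{itemize}
\item {\em Moments.} For every unit vector $b$, the variance of $b\cdot x$ is at least $1/\kappa$, and for every $j$ its central moment of order $2j$ is at most $(\kappa j)^j$.
\item {\em Spread.} If $|b|=1$ and $\|b\|_\infty\le\tau$, then $U(|b\cdot x-\theta|\le\tau)\le\kappa\tau$ for every $\theta$.
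\item {\em Transport.} For every $\nu$ with $\KL(\nu\|U)<\infty$ and every $0<\eta\le1$, there are a coupling of $x\sim\nu$ with $z\sim U$ and a matrix $A\succeq0$ such that
\[
\E(x-z)(x-z)^T\preceq\eta I+A,\qquad \tr A\le\kappa\,\KL(\nu\|U)/\eta .
\]
\item {\em Resolution.} Every halfspace equals $\sign(a)$ almost surely, for some affine function $a$ with $U\big(|a|\le\delta2^{-\kappa d^2}|\nabla a|\big)\le\kappa\delta$ for all $\delta>0$.
\end{itemize}
\end{definition}

The last property is used only to bound numerical precision.

\begin{proposition}\label{prop:examples}
For every $c>0$ there is $\kappa$ such that the following distributions are $\kappa$-tame.
\begin{enumerate}
\item High temperature Ising models: $U(x)\propto\exp(\frac12x^TJx+h\cdot x)$ on $\{\pm1\}^d$, where $J$ is symmetric, $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-c$, and $|h_i|+\sum_j|J_{ij}|\le1/c$ for all $i$. The case $J=0$ gives product distributions.
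\item Distributions whose one dimensional marginals have density at most $1/c$, and which satisfy Talagrand's inequality $W_2^2(\nu,U)\le\KL(\nu\|U)/c$ for all $\nu$. Examples are the Gaussian, isotropic strongly log-concave distributions, and the uniform distribution on $\sqrt d\,S^{d-1}$ for $d\ge3$.
\end{enumerate}
\end{proposition}

{\bf Smoothness.} As in \cite{DIKM}, a distribution $\nu$ is {\em $(q,\sigma)$-smooth} if $\nu(E)\le U(E)^{1/q}/\sigma$ for every event $E$. Here $q\ge1$, and $q=1$ is the density bound of theorem \ref{thm:main}. Rejection sampling from $\nu$ with acceptance probability $p$ gives a $(q,p\sigma)$-smooth distribution.

{\bf Conventions.} Throughout, $U$ is $\kappa$-tame and $\nu$ is $(q,\sigma)$-smooth. We subtract an estimate of the mean of $U$, so that $|\E_Ux|\le1$. The numbers $\kappa,q,k,\mu$ are constants, and $O(\cdot)$ may depend on anything declared constant. Put
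\[
L=1+\ln(d/\sigma).
\]
{\em Polynomial} means $e^{O(L)}$. A subspace is {\em small} if it has dimension $O(L)$. A list is {\em short} if it has polynomial length. {\em W.h.p.} means with probability at least $1-e^{-CL}$, where the constant $C$ is ours to choose and affects only the degrees of the polynomials.

For an affine function $a$, we write $\dist(a,Y)$ for the distance from $\nabla a$ to the subspace $Y$. We write $[t]_K$ for $t$ clipped to $[-K,K]$. On $\mathbb C^N$ we use the norm $\|v\|^2=\avg_j|v_j|^2$.

Each subroutine uses fresh samples, and is stopped if it exceeds its bound on time or on output size. We count arithmetic operations and eigendecompositions over the reals. Convex programs are solved by the ellipsoid method. Its exponentially small error is absorbed by the slack in our inequalities, so we treat the solutions as exact.

\begin{lemma}[smooth distributions]\label{lem:smooth}
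We have $\KL(\nu\|U)\le q(1+\ln\frac1\sigma)$, and each moment of $|x|$ of constant order is polynomial. In polynomial time we can find a small subspace $Y_0$ such that w.h.p.
\begin{equation}\label{eq:Y0}
\E_\nu(b\cdot x)^2\le C_0|b|^2\quad\text{for all }b\perp Y_0,
\end{equation}
where $C_0$ depends only on $\kappa$.
\end{lemma}

By Chebyshev's inequality, a polynomial sample therefore estimates all moments of constant order to inverse polynomial accuracy, w.h.p.

\subsubsection{Features from optimal transport}

Polynomial regression \cite{KKMS} rests on approximating functions of $b\cdot x$ by polynomials of low degree. This can fail under $\nu$, whose tails may be much heavier than those of $U$. By the transport property, however, we can move each $x\sim\nu$ to a point $z\sim U$ in such a way that $b\cdot x\approx b\cdot z$ for all $b$ orthogonal to $O(L)$ exceptional directions. Polynomials in $z$ would then be good features.

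We do not compute this coupling. A semidefinite program instead assigns to each sample point a list of pseudo-moments of $z$, and these serve equally well.

\begin{theorem}[transport]\label{thm:transport}
Let $R,\eta>0$ be constants, and let $x_1,\ldots,x_N$ be independent samples from $\nu$, where $N$ is at least a suitable polynomial. In time $\poly(N,e^L)$ we can compute a small subspace $W\subset\R^d$ and a subspace $V_0\subset\mathbb C^N$ of polynomial dimension, with both dimension bounds independent of $N$, such that w.h.p. every $b\perp W$ with $|b|\le R$ satisfies:
\begin{enumerate}
\item The vector $(e^{ib\cdot x_j})_{j\le N}$ is within distance $\eta$ of $V_0$.
\item $\left|\avg_je^{ib\cdot x_j}-\E_Ue^{ib\cdot z}\right|\le\eta$.
\end{enumerate}
\end{theorem}

The dimension of $W$ is {\em linear} in $L$, so exhaustive search in $W$ takes polynomial time. The corresponding subspace in \cite{DKM} has dimension $\poly(L)$, which is the source of the quasi-polynomial running time there.

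\subsubsection{Localization}

Theorem \ref{thm:transport} handles linear functions of bounded norm, up to constant accuracy. This is not enough, since most of $\nu$ may lie very close to the boundary of the target halfspace. On the cube the distance to the boundary can range over $\Omega(d)$ different scales. The next theorem removes all scales but one.

\begin{theorem}[offsets]\label{thm:offsets}
For every constant $\beta>0$ there are a constant $C$ and a polynomial time algorithm that, given unlabeled samples from $\nu$, outputs a short list of efficiently computable functions $g:\R^d\to[-C,C]$ with the following property. For each fixed halfspace $f$, w.h.p. there are $g$ in the list and $b\perp Y_0$ with $|b|\le C$ such that
\[
\nu\big(f(x)\,(g(x)+b\cdot x)<1\big)\le\beta .
\]
\end{theorem}

Thus every halfspace becomes a large margin halfspace after we add one of polynomially many known offsets.

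\subsubsection{The PTAS and its analysis}

The outer loop is the agnostic booster of Kalai and Kanade \cite{KK}. The weak learner is described in lemma \ref{lem:weak}. It computes the offsets, solves the transport program, and runs least squares regression on the resulting features.

\begin{algorithm}[H]
\caption{A PTAS for $\ch_k$ under smooth distributions}\label{alg:ptas}
\begin{algorithmic}
\STATE \textbf{Input:} $\sigma,\epsilon$, examples from $\cd$, and samples from $U$.
\STATE \textbf{Parameters:} a step size $\lambda$ and a number of rounds $T$.
\end{algorithmic}
\begin{algorithmic}[1]
\STATE Set $H_0=0$.
\FOR{$t=0,\ldots,T-1$}
\STATE Let $\omega(x,y)=\min(1,e^{-yH_t(x)})$, and let $\cd_t$ be $\cd$ reweighted by $\omega$.
\STATE Run the weak learner on $\cd_t$ and obtain $u_t$ (take $u_t=0$ if it is stopped).
\STATE Let $u\in\{u_t,-\sign(H_t)\}$ maximize an estimate of $\E_\cd[\omega\,y\,u(x)]$. Set $H_{t+1}=H_t+\lambda u$.
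\ENDFOR
\STATE Return the classifier $\sign(H_t)$ with the least error on a fresh sample.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[main -- detailed]\label{thm:detailed}
Fix $\kappa,q,k$ and $0<\mu\le1$. Suppose that $U$ is $\kappa$-tame and that the marginal of $\cd$ is $(q,\sigma)$-smooth. For a suitable choice of $\lambda$ and $T$, algorithm \ref{alg:ptas} satisfies:
\begin{itemize}
\item With probability at least $2/3$, its output has error at most $(1+\mu)\opt+\epsilon$.
\item It runs in time $\left(\frac{2d}{\sigma\epsilon}\right)^{O(1)}$, and its output can be evaluated within the same bound.
\end{itemize}
\end{theorem}

{\bf Proof outline.} Suppose that the current error exceeds $(1+\mu)\opt+\epsilon$. Then either $-\sign(H_t)$ makes progress, or the best function in $\ch_k$ has correlation $\Omega(\mu)$ with the labels under $\cd_t$. The marginal of $\cd_t$ is still smooth. So it suffices to approximate that function to {\em constant} accuracy by a linear space of polynomial dimension. Theorems \ref{thm:transport} and \ref{thm:offsets} together provide such a space.

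The main work is theorem \ref{thm:offsets}. Let the target be $\sign(a)$. Normalize $a$ so that $|a|\le1$ on all but a small constant fraction $\eta_0$ of the mass, and call such a function {\em flat}. There are three steps.
\begin{enumerate}
\item If $a$ is within constant distance of a known small subspace and is often close to $0$, we can enlarge the subspace and get much closer to $a$ (section \ref{sec:zoom}). The reason is that the remaining part of $\nabla a$ has either a large coordinate or a large projection on the subspace $W$ of a suitable slice of $\nu$.
\item Flat functions can have huge norm, but in only $O(L)$ directions, because each such direction costs entropy. Using step 1 and a volume argument, we find a small subspace within constant distance of $a$ (section \ref{sec:flat}). This treats all the large scales at once.
\item If $a$ is rarely close to $0$, we are done. Otherwise, step 1 yields an explicit approximation of $a$, which classifies a constant fraction of the mass. We remove this part and renormalize. The mass decays geometrically, so the recursion has constant depth (section \ref{sec:offsets}).
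\end{enumerate}

\subsection{Related work}\label{sec:related}

{\bf Upper bounds.} Polynomial regression achieves $\opt+\epsilon$ in time $d^{\poly(k/\epsilon)}$ on the cube and in Gaussian space \cite{KOS,KKMS}. For halfspaces, a similar bound holds under high temperature Ising models \cite{CGMV}. For one homogeneous halfspace, localization gives a constant factor \cite{ABL}, a PTAS on the sphere \cite{Dan15}, and a proper PTAS for the Gaussian \cite{DKKTZ}. For one general halfspace, constant factors are known under Gaussian \cite{DKS} and log-concave \cite{Zheng} marginals. On the uniform cube, Chandrasekaran, Klivans, Stavropoulos and Vasilyan \cite{CKSV} obtain error $O(\opt^{1/25})+\epsilon$ in polynomial time.

The closest works are those of Diakonikolas, Kane and Ma \cite{DKM}, for log-concave marginals, and of Diakonikolas, Iakovidis, Kane and Ma \cite{DIKM}, for marginals that are smooth relative to the Gaussian. Both achieve $(1+\mu)\opt+\epsilon$ for $\ch_k$, in time polynomial in $d$ and quasi-polynomial in $1/\epsilon$. They also cover other multi-index models, and \cite{DIKM} has the explicit dimension exponent $\poly(k/\mu)$. The plan of boosting a weak learner that tolerates conditioning appears in \cite{DKM}. Their weak learners partition space recursively until moments match, and use the continuity of the reference measure. Ours is different.

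{\bf Lower bounds.} For one halfspace under the Gaussian, error $\opt+\epsilon$ requires complexity $d^{\Omega(1/\epsilon^2)}$ in the statistical query model \cite{DKPZ}, and super-polynomial time under lattice assumptions \cite{Tie,DKR}. Without distributional assumptions, every constant ratio is hard under an assumption on random $K$-XOR, even on the cube \cite{Dan16}.

{\bf Techniques.} The transport inequalities and the sequential coupling go back to Marton \cite{Marton} and Talagrand \cite{Tal}. Moment relaxations of optimal transport are studied in \cite{MN}. The principle that a dense set is atypical in only logarithmically many directions is that of Chang's lemma \cite{Chang}. The distinction between large coordinates and regular vectors is as in \cite{Ser}. Our volume argument follows the construction of barycentric spanners \cite{AK}. Predicting by inserting the test point into the sample is in the spirit of learning by refutation \cite{KL,Vad}.

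\section{Proof of theorem \ref{thm:detailed}}\label{sec:proof}

In this section we assume lemma \ref{lem:smooth} and theorems \ref{thm:transport} and \ref{thm:offsets}. We first combine them into a single linear space. A function on $\R^d$ is identified with its vector of values on the sample.

\begin{lemma}[approximating subspace]\label{lem:subspace}
Let $0<\beta<1$ be constant, and let $x_1,\ldots,x_N$ be independent samples from $\nu$, where $N$ is at least a suitable polynomial. Using additional unlabeled samples and time $\poly(N,e^L)$, we can compute a subspace $V\subset\R^N$ such that $\E\dist(f,V)^2\le\beta$ for every $f\in\ch_k$. The dimension of $V$ is at most a polynomial $n_0$ that does not depend on $N$.
\end{lemma}

\begin{proof}
Let $f=F(f_1,\ldots,f_k)$ and $\beta'=\beta/(100k)$. Apply theorem \ref{thm:offsets} with accuracy $\beta'$ to the additional samples, and let $g_l,b_l$ be the offset and the vector for $f_l$. Put $t(x)=(g_l(x)+b_l\cdot x)_{l\le k}$. By (\ref{eq:Y0}) there is a constant $K$ such that, outside a set of $\nu$-measure $2k\beta'$,
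\[
t(x)\in Q:=\{t:1\le|t_l|\le K\text{ for all }l\}\qquad\text{and}\qquad f(x)=F(\sign t(x)).
\]
Extend $F\circ\sign$ from $Q$ to a continuous periodic function bounded by $1$. By the Weierstrass theorem, it is uniformly within $\sqrt{\beta'}$ of a trigonometric polynomial $\Psi(t)=\sum_{\xi\in\Xi}c_\xi e^{i\xi\cdot t}$. There are finitely many functions $F$, so we may take $\Xi$ to be a fixed finite set and $\sum|c_\xi|$ to be bounded by a constant. Since $|\Psi|\le2$,
\[
\E_\nu|f-\Psi(t)|^2\le\beta'+9\cdot2k\beta'\le19k\beta'.
\]
Write $g=(g_1,\ldots,g_k)$ and $b_\xi=\sum_l\xi_lb_l$. Then $\Psi(t(x))=\sum_\xi c_\xi e^{i\xi\cdot g(x)}e^{ib_\xi\cdot x}$, where $b_\xi\perp Y_0$ and $|b_\xi|$ is at most a constant $R$.

Apply theorem \ref{thm:transport} to $x_1,\ldots,x_N$ with this $R$ and a small constant $\eta$. Let $\cal N$ be an $\eta$-net of the ball of radius $R$ in the small subspace $W'=(Y_0+W)\cap Y_0^\perp$. It has polynomial size. Define $V$ to be the span of the real and imaginary parts of the coordinatewise products
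\[
e^{i\xi\cdot g(x)}\,e^{iw\cdot x}\,v,\qquad\xi\in\Xi,\quad w\in{\cal N},\quad v\in V_0,
\]
where $g$ ranges over all $k$-tuples of offsets from the list. Its dimension is polynomial and is bounded independently of $N$.

Write $b_\xi=b'+b''$ with $b'\in W'$ and $b''\perp Y_0+W$, and pick $w\in\cal N$ with $|b'-w|\le\eta$. W.h.p. the empirical version of (\ref{eq:Y0}) holds with $C_0+1$ in place of $C_0$. Hence
\[
\|e^{ib_\xi\cdot x}-e^{iw\cdot x}e^{ib''\cdot x}\|\le\|(b'-w)\cdot x\|\le\eta\sqrt{C_0+1}.
\]
Also, $e^{ib''\cdot x}$ is within $\eta$ of $V_0$. So if $\eta$ is small enough, the real part of $\Psi(t)$ is within $\sqrt{\beta'}$ of $V$. The function $t$ is independent of $x_1,\ldots,x_N$, and $\dist(f,V)\le1$ always. Therefore $\E\dist(f,V)^2$ is at most $38k\beta'+2\beta'$ plus the failure probability, and this is at most $\beta$.
\end{proof}

\begin{lemma}[weak learner]\label{lem:weak}
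Let $\gamma>0$ be constant. Suppose that the marginal of $(x,y)$ is $(q,\sigma)$-smooth and that $\E[yf(x)]\ge\gamma$ for some $f\in\ch_k$. In polynomial time we can find an efficiently computable $u:\R^d\to[-1,1]$ such that w.h.p. $\E[yu(x)]\ge\alpha$, where $1/\alpha$ is a fixed polynomial.
\end{lemma}

\begin{proof}
Apply lemma \ref{lem:subspace} with $\beta=\gamma^2/4$ and $N\ge8n_0/\gamma^2$ to a labeled sample. Let $\Pi$ be the orthogonal projection onto $V$, and let $y$ be the vector of labels. Since $\|\Pi f\|\le1$,
\[
\|\Pi y\|\ge\langle y,\Pi f\rangle\ge\langle y,f\rangle-\dist(f,V).
\]
Hence $\E\|\Pi y\|\ge\gamma/2$ and $\E\|\Pi y\|^2\ge\gamma^2/4$. The diagonal of $\Pi$ contributes $\dim(V)/N\le\gamma^2/8$ to $\|\Pi y\|^2=\frac1N\sum_{i,j}\Pi_{ij}y_iy_j$. It follows that
\begin{equation}\label{eq:offdiag}
\avg_i\E\Big[y_i\sum_{j\ne i}\Pi_{ij}y_j\Big]\ge\gamma^2/8.
\end{equation}
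Define a random hypothesis $u$ as follows. Choose $i\in[N]$ uniformly. Draw and store the examples $(x_j,y_j)$ for $j\ne i$, together with the additional samples and random bits used in lemma \ref{lem:subspace}. On input $x$, set $x_i=x$, compute $V$ (taking $V=\{0\}$ if the computation fails), and return
\[
u(x)=\frac1{\sqrt N}\sum_{j\ne i}\Pi_{ij}y_j .
\]
This is well defined because $V$ does not depend on the labels. The rows of $\Pi$ have Euclidean length at most $1$, so $|u|\le1$. Put $\alpha=\gamma^2/(32\sqrt N)$. By (\ref{eq:offdiag}), the expected correlation of $u$ with the label is at least $4\alpha$. So the correlation is at least $2\alpha$ with probability at least $2\alpha$. Draw $O(L/\alpha)$ such hypotheses, estimate their correlations to within $\alpha/2$, and return the best.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:detailed}]
Put $\epsilon'=\epsilon/4$ and fix $f\in\ch_k$ with $\Err_\cd(f)\le\opt+\epsilon'$. Let $\alpha$ be as in lemma \ref{lem:weak}, for $\gamma=\mu/3$ and with $\sigma\epsilon'$ in place of $\sigma$. Take $\lambda=\epsilon'\alpha/2$ and $T=\lceil3/\lambda^2\rceil$. By repetition and validation, we may assume that each call to the weak learner fails with probability at most $1/(10T)$.

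Call round $t$ {\em bad} if $s=\sign(H_t)$ satisfies $\Delta:=\Err_\cd(s)-\Err_\cd(f)>\mu\Err_\cd(f)+\epsilon'$. We claim that in a bad round one of the two candidates has $\E[\omega yu]\ge2\lambda$. We have $\omega=1$ when $s(x)\ne y$, and $\omega\le1$ always. Therefore $\E\omega\ge\epsilon'$, and
\[
\E[\omega yf]+\E[\omega y(-s)]\ge2\Pr(f=y\ne s)-2\Pr(s=y\ne f)=2\Delta .
\]
If the second term is at least $\Delta$, then $-s$ proves the claim. Otherwise $\E[\omega yf]\ge\mu\Err_\cd(f)$, and so
\[
\E\omega\le\E[\omega yf]+2\Err_\cd(f)\le\tfrac3\mu\E[\omega yf].
\]
Thus $f$ has correlation at least $\mu/3$ under $\cd_t$. Since $\E\omega\ge\epsilon'$, we can sample $\cd_t$ by rejection, and its marginal is $(q,\sigma\epsilon')$-smooth. Lemma \ref{lem:weak} gives $\E[\omega yu_t]\ge\epsilon'\alpha=2\lambda$, which proves the claim. With estimates accurate to $\lambda/2$, the chosen candidate has $\E[\omega yu]\ge\lambda$.

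Let $\ell(r)=1-r$ for $r\le0$ and $\ell(r)=e^{-r}$ for $r>0$. Its derivative is $1$-Lipschitz, and $\omega=-\ell'(yH_t)$. So in a bad round
\[
\E\ell(yH_{t+1})\le\E\ell(yH_t)-\lambda\E[\omega yu]+\lambda^2/2\le\E\ell(yH_t)-\lambda^2/2 .
\]
This potential starts at $1$ and is nonnegative, so some round is not bad. The last step of the algorithm loses at most another $\epsilon'$. The final error is at most $(1+\mu)(\opt+\epsilon')+2\epsilon'\le(1+\mu)\opt+\epsilon$.

Each $u_t$ is evaluated from its own stored sample, without calling earlier hypotheses. Hence $H_0(x),\ldots,H_T(x)$ can be computed one after the other in polynomial time.
\end{proof}

\section{Transport}\label{sec:transport}

We will use the following remark several times. If $A\succeq0$, then at most $\tr(A)/\eta$ of its eigenvalues exceed $\eta$. So $b^TAb\le\eta|b|^2$ on a subspace of codimension at most $\tr(A)/\eta$.

\subsection{Smooth distributions: proof of lemma \ref{lem:smooth}}

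Smoothness implies that $\nu$ has a density $\rho$ with respect to $U$. Markov's inequality gives $U(\rho>e^t)\le e^{-t}$, and so $\nu(\rho>e^t)\le e^{-t/q}/\sigma$. Hence
\[
\KL(\nu\|U)=\E_\nu\ln\rho\le\int_0^\infty\min(1,e^{-t/q}/\sigma)\,dt=q(1+\ln\tfrac1\sigma).
\]
Similarly, $\nu(|x|>t)\le(O(d)/t^2)^{j/q}/\sigma$ for every constant $j$. Integrating this bounds the moments.

The transport property with $\eta=1$ gives $\E_\nu xx^T\preceq2\E_Uzz^T+2I+2A\preceq C_1I+2A$, where $C_1$ depends only on $\kappa$ and $\tr A=O(L)$. Estimate $\E_\nu xx^T$ to within $1$ in operator norm. The estimate has at most $2\tr A$ eigenvalues above $C_1+2$. Let $Y_0$ be the span of their eigenvectors. Then (\ref{eq:Y0}) holds with $C_0=C_1+3$. \qed

\subsection{The semidefinite program: proof of theorem \ref{thm:transport}}

We will choose a large constant $D$, a small constant $\gamma$, and an inverse polynomial $\delta$. Let $H=q(1+\ln\frac1\sigma)$. For each monomial $z^\alpha$ of degree at most $2D$, let $m_\alpha$ be an estimate of $\E_Uz^\alpha$ to within $\delta/2$.

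The unknowns of the program are a matrix $A\succeq0$ and linear functionals $\Lambda_1,\ldots,\Lambda_N$ on the polynomials of degree at most $2D$ in $z\in\R^d$. The constraints are
\begin{align}
&\Lambda_j[1]=1,\qquad\Lambda_j[p^2]\ge0&&\text{for all }j\text{ and all }p\text{ of degree}\le D,\label{eq:sdp1}\\
&\big|\avg_j\Lambda_j[z^\alpha]-m_\alpha\big|\le\delta&&\text{for all }|\alpha|\le2D,\label{eq:sdp2}\\
&\avg_j\Lambda_j\big[(z-x_j)(z-x_j)^T\big]\preceq2\gamma I+A,&&\tr A\le\kappa H/\gamma.\label{eq:sdp3}
\end{align}
This is a semidefinite program of size $\poly(N,d)$.

The program is feasible w.h.p. To see this, take the coupling given by the transport property with parameter $\gamma$, and extend each $x_j$ to an independent pair $(x_j,z_j)$ from this coupling. Let $\Lambda_j$ be evaluation at $z_j$. Then (\ref{eq:sdp1}) is clear, and (\ref{eq:sdp2}) and (\ref{eq:sdp3}) follow from Chebyshev's inequality and lemma \ref{lem:smooth}.

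Take any solution. Let $W$ be spanned by the eigenvectors of $A$ with eigenvalue above $\gamma$, so that $\dim W\le\kappa H/\gamma^2$. Let $V_0$ be spanned by the vectors $(\Lambda_j[z^\alpha])_{j\le N}$ with $|\alpha|\le D$.

Fix $b\perp W$ with $|b|\le R$. By (\ref{eq:sdp3}),
\[
\avg_j\Lambda_j[(b\cdot z-b\cdot x_j)^2]\le3\gamma R^2 .
\]
Let $P$ be the Taylor polynomial of $e^{it}$ of degree $D-1$. For real $s$ and $t$,
\[
|e^{is}-P(t)|^2\le2(s-t)^2+2t^{2D}/D!^2 .
\]
For fixed $s$, the difference of the two sides is a nonnegative polynomial in the single variable $t$, and is therefore a sum of squares. So the inequality survives when we put $s=b\cdot x_j$ and $t=b\cdot z$ and apply $\Lambda_j$. By (\ref{eq:sdp1}) we also have $|\Lambda_j[p]|^2\le\Lambda_j[|p|^2]$ for complex $p$ of degree at most $D$. Hence
\[
\avg_j\big|e^{ib\cdot x_j}-\Lambda_j[P(b\cdot z)]\big|^2\le6\gamma R^2+\frac{2\avg_j\Lambda_j[(b\cdot z)^{2D}]}{D!^2}\le6\gamma R^2+\frac{2(CDR^2)^D+2}{D!^2},
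\]
where $C$ depends only on $\kappa$. The last step uses (\ref{eq:sdp2}), the moment bounds of $U$, and $\delta\le\frac12(1+R\sqrt d)^{-2D}$. For large $D$ and small $\gamma$, the right side is at most $(\eta/3)^2$. Since $(\Lambda_j[P(b\cdot z)])_j\in V_0$, part 1 follows.

For part 2, the averages of $e^{ib\cdot x_j}$ and of $\Lambda_j[P(b\cdot z)]$ differ by at most $\eta/3$. By (\ref{eq:sdp2}), the latter is within $\eta/3$ of $\E_UP(b\cdot z)$ if $\delta$ is small enough. Finally, $|\E_UP(b\cdot z)-\E_Ue^{ib\cdot z}|\le\E_U|b\cdot z|^D/D!\le\eta/3$ for large $D$. \qed

\subsection{Tame measures: proof of proposition \ref{prop:examples}}

We use two standard facts \cite{Tal,OV,BGL}. First, a $c$-strongly log-concave measure satisfies $W_2^2\le\frac2c\KL$, and so does the uniform measure on a sphere of Ricci curvature at least $c$. Second, such an inequality implies that $1$-Lipschitz functions are subgaussian.

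{\bf Continuous measures.} For transport, take an optimal coupling and $A=\E(x-z)(x-z)^T$. The upper bound on the moments follows from the second fact. The bound on the marginal densities gives the lower bound on the variance, spread, and resolution.

{\bf Ising models.} Resolution holds because every halfspace on the cube has a representation with integer weights of size $2^{O(d\log d)}$ and a half-integer threshold \cite{Muroga}.

For the other properties we write $U$ as a mixture of product measures, as in \cite{BB}. Adding a multiple of $I$ to $J$ does not change $U$, so assume that $0\preceq J\preceq(1-c)I$. Let $\phi=J^{1/2}x+g$, where $g\sim N(0,I)$ is independent of $x$. Under $U$, the joint density of $(x,\phi)$ is proportional to $\exp(r\cdot x-|\phi|^2/2)$, where $r=h+J^{1/2}\phi$. So given $\phi$, the coordinates of $x$ are independent with means $t_i(\phi)=\tanh r_i$. The map $t$ is $1$-Lipschitz. The density of $\phi$ is proportional to $e^{-|\phi|^2/2}\prod_i\cosh r_i$, and is $c$-strongly log-concave.

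{\em Moments and spread.} Fix a unit vector $b$. The variable $b\cdot(x-t(\phi))$ is subgaussian by Hoeffding's inequality, and $b\cdot t(\phi)$ is a Lipschitz function of $\phi$. This bounds the central moments. The conditional variance of $b\cdot x$ is $S=\sum_ib_i^2\cosh^{-2}r_i$. Since $r=h+Jx+J^{1/2}g$, each $r_i$ is a bounded variable plus a Gaussian of variance at most $1$. By convexity,
\[
\E[1/S]\le\sum_ib_i^2\,\E\cosh^2r_i=O(1).
\]
So the variance of $b\cdot x$ is at least $\E S=\Omega(1)$. If $\|b\|_\infty\le\tau$, the Berry--Esseen theorem gives $U(|b\cdot x-\theta|\le\tau\mid\phi)=O(\tau/\sqrt S)$. Averaging over $\phi$ gives spread.

{\em Transport.} Suppose that a random vector $\Delta$ can be written as $m+\zeta$, where the coordinates of $\zeta$ are mutually orthogonal and $\E\zeta_i^2\le2\E|m_i|$. Using $4|m_i|\le\eta+4m_i^2/\eta$, we get
\begin{equation}\label{eq:disp}
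\E\Delta\Delta^T\preceq2\E mm^T+4\,\mathrm{diag}(\E|m_i|)\preceq\eta I+A,\qquad\tr A\le6\E|m|^2/\eta .
\end{equation}
Note that if two $\pm1$ variables have means that differ by $m_i$ and are coupled optimally, then their difference has second moment $2|m_i|$.

Now draw $x\sim\nu$ and define $\phi$ as above. By the chain rule,
\[
H:=\KL(\nu\|U)=\KL(\nu_\phi\|U_\phi)+\E_{\phi\sim\nu_\phi}\KL\big(\nu(\cdot|\phi)\,\|\,U(\cdot|\phi)\big).
\]
Given $\phi$, couple $x$ with $x'\sim U(\cdot|\phi)$ one coordinate at a time, using at each step the optimal coupling of the conditional laws. Let $m_i$ be the expectation of $x_i-x_i'$ given $\phi$ and the previous coordinates. The coordinates of $x-x'-m$ are martingale differences. Pinsker's inequality and the chain rule give $\E|m|^2\le2H$. So (\ref{eq:disp}) applies to $x-x'$.

Next, couple $\phi$ with $\phi'\sim U_\phi$ so that $\E|\phi-\phi'|^2\le2H/c$, with $\phi'$ independent of $(x,x')$ given $\phi$. Given $(\phi,\phi')$, couple $x'$ with $z\sim U(\cdot|\phi')$ optimally and independently in each coordinate. Then $z\sim U$, and (\ref{eq:disp}) applies to $x'-z$ with $m=t(\phi)-t(\phi')$, which has $\E|m|^2\le2H/c$. The second moment matrix of $x-z$ is at most twice the sum of those of $x-x'$ and $x'-z$. Replacing $\eta$ by $\eta/4$ completes the proof. \qed

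\section{Localization}\label{sec:local}

In this section we prove theorem \ref{thm:offsets}. Fix $Y_0$ satisfying (\ref{eq:Y0}). A {\em region} is a distribution $\nu'$ obtained by conditioning $\nu$ on a known event whose probability is at least a constant. A region is smooth, can be sampled by rejection, and satisfies
\begin{equation}\label{eq:region}
\E_{\nu'}(b\cdot x)^2=O(|b|^2)\quad\text{for all }b\perp Y_0 .
\end{equation}
All affine functions in this section have gradients of norm at most $M=2^{\kappa d^2}e^{CL}$, for a large constant $C$.

Each lemma produces a list without knowing the affine function $a$ that appears in its guarantee. The function $a$ may depend on earlier random choices, but not on the fresh samples that the lemma uses.

\subsection{Nets in a small subspace}

The size of the following net does not depend on $M$.

\begin{lemma}[nets]\label{lem:net}
Let $K\ge1$ and $0<\tau,\eta\le1$ be constants, and let $\nu'$ be a region. Let $\cal K$ be a small subspace, or its intersection with a given halfspace. In polynomial time we can compute a short list of affine functions with gradients in $\cal K$, with the following property. If $\nabla a\in\cal K$, then w.h.p. some $a'$ in the list has
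\[
\nu'\big(\,|[a']_K-[a]_K|>\tau\,\big)\le\eta .
\]
\end{lemma}

\begin{proof}
Draw $n=O(L)$ points $x_j$ from $\nu'$. Let $\Gamma\subset[-K,K]$ be a grid of constant size that comes within $\tau/4$ of every point of this interval. For each $t\in\Gamma^n$, look for an affine $a'$ with $\nabla a'\in\cal K$, $|\nabla a'|\le M$, and $|[a'(x_j)]_K-t_j|\le\tau/2$ for all $j$. These constraints are convex. List one solution for each feasible $t$.

For the vector $t$ nearest to $([a(x_j)]_K)_j$, the function $a$ itself is feasible. The listed solution then satisfies $|[a']_K-[a]_K|\le\tau$ at all the sample points. Now $[a']_K-[a]_K>\tau$ holds if and only if $a'-a>\tau$, $a'>\tau-K$ and $a<K-\tau$. So, as $a'$ varies, the sets $\{|[a']_K-[a]_K|>\tau\}$ are a fixed Boolean combination of six halfspaces in dimension $O(L)$. They have VC dimension $O(L)$. By the $\epsilon$-net theorem \cite{BEHW}, w.h.p. each such set of measure above $\eta$ contains a sample point.
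\end{proof}

\subsection{Approaching a function that is often small}\label{sec:zoom}

It is important that the constant $C_\beta$ in the next lemma does not depend on $R$.

\begin{lemma}[refinement]\label{lem:zoom}
For each $0<\beta<1$ there is $C_\beta$, depending only on $\beta$ and $\kappa$, such that the following holds for every constant $R$. Given a region $\nu'$ and a small subspace $Y\supset Y_0$, we can compute in polynomial time a short list of small subspaces $Y'\supset Y$. If
\[
\dist(a,Y)\le R\qquad\text{and}\qquad\nu'(|a|\le1)\ge\beta,
\]
then w.h.p. $\dist(a,Y')\le C_\beta$ for some $Y'$ in the list.
\end{lemma}

\begin{proof}
Let $\tau_0=\beta/(64\kappa)$, $\tau=\tau_0\sqrt\beta/24$ and $C_\beta=1/\tau$. We describe a step that turns $Y$ into a short list of small subspaces containing $Y$. If $\dist(a,Y)>C_\beta$, then for one of them the squared distance to $a$ is smaller by a factor $1-c$, where $c>0$ is a constant. The lemma follows by repeating this step a constant number of times on all the listed subspaces, and keeping all of them.

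Divide $a$ by $\dist(a,Y)$ and write the result as $a_0+b\cdot x$, where $\nabla a_0\in Y$, $b\perp Y$ and $|b|=1$. Then
\[
\nu'(|a_0+b\cdot x|\le\tau)\ge\beta .
\]
We must list a subspace on which the projection of $b$ has length $\Omega(1)$. First, list $Y+\R e_i$ for every $i\in[d]$. This suffices unless $\|b\|_\infty\le\tau_0$, which we now assume.

{\em Finding a slice on which $b\cdot x$ is concentrated.} By (\ref{eq:region}) there is a constant $K$ with $\nu'(|b\cdot x|>K-1)\le\beta/4$. Lemma \ref{lem:net}, applied to $Y$ with parameters $K,\tau,\beta/4$, lists an approximation $a'$ of $a_0$. Let $\cal E$ be the event that
\[
|a_0+b\cdot x|\le\tau,\qquad|b\cdot x|\le K-1,\qquad|[a']_K-[a_0]_K|\le\tau .
\]
Then $\nu'({\cal E})\ge\beta/2$. On $\cal E$ neither function is clipped, so $|a'|\le K$ and $|a'+b\cdot x|\le2\tau$.

Divide $[-K,K]$ into $p=\lceil K/\tau\rceil$ intervals of length at most $2\tau$. Call their preimages under $a'$ {\em slices}. The slices of measure below $\beta/(4p)$ have total measure at most $\beta/4$. So some slice $S$ has $\nu'(S)\ge\beta/(4p)$ and $\nu'({\cal E}\mid S)\ge\beta/4$. The distribution $\nu''=\nu'|_S$ is a region, and for some $\theta$,
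\begin{equation}\label{eq:ball}
\nu''(|b\cdot x-\theta|\le3\tau)\ge\beta/4 .
\end{equation}
For every listed $a'$ and every slice, the algorithm applies theorem \ref{thm:transport} to a sample from that slice, with radius $1/\tau$ and accuracy $\beta/32$. It adds $Y+W$ to the list.

{\em The projection of $b$ on $Y+W$ is large.} Let $x_j$ be the sample from $\nu''$, and let
\[
\psi(t)=\left(\frac{\sin(t/3\tau)}{t/3\tau}\right)^2 .
\]
This is the characteristic function of a random variable $\xi$ with $|\xi|\le1/\tau$, so it is $(1/\tau)$-Lipschitz. It satisfies $0\le\psi(t)\le\min(1,9\tau^2/t^2)$, and $\psi(t)\ge0.7$ for $|t|\le3\tau$. By (\ref{eq:ball}) and by the spread of $U$, w.h.p.
\[
\avg_j\psi(b\cdot x_j-\theta)\ge\frac\beta8,\qquad\E_U\psi(b\cdot z-\theta)\le\kappa\tau_0+\frac{9\tau^2}{\tau_0^2}=\frac\beta{32}.
\]
Write $b=b_1+b_2$, with $b_1\in Y+W$ and $b_2\perp Y+W$. Apply part 2 of theorem \ref{thm:transport} to $\xi b_2$, multiply by $e^{-i\xi\theta}$, and average over $\xi$. This gives
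\[
\big|\avg_j\psi(b_2\cdot x_j-\theta)-\E_U\psi(b_2\cdot z-\theta)\big|\le\beta/32 .
\]
The vector $b_1=b-b_2$ is orthogonal to $Y_0$. By the empirical version of (\ref{eq:region}) and the moment bounds of $U$, replacing $b_2$ by $b$ changes each of the two averages by $O(|b_1|)$. Hence $O(|b_1|)\ge\beta/8-\beta/32-\beta/32$, and so $|b_1|=\Omega(1)$.
\end{proof}

\subsection{Flat functions}\label{sec:flat}

Call $a$ {\em $\eta$-flat} on $\nu'$ if $\nu'(|a|>1)\le\eta$.

\begin{lemma}[few large directions]\label{lem:count}
There are $0<\eta_0<1/10$ and $R_0\ge1$, depending only on $\kappa$, such that the following holds. Let $\nu'$ be a region, and let $n$ be at least a large constant times $L$. If $a_1,\ldots,a_n$ are $4\eta_0$-flat and have gradients $w_1,\ldots,w_n$, then at most $n/4$ eigenvalues of $X=\sum_jw_jw_j^T$ are at least $R_0^2$.
\end{lemma}

\begin{proof}
For $x\sim\nu'$ let $S=\{j:|a_j(x)|\le1\}$, and let $\nu_S$ be the law of $x$ given $S$. We have $\E[n-|S|]\le4\eta_0n$. The entropy of $S$ is at most $nh_2(4\eta_0)$, where $h_2$ is the binary entropy. Therefore
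\[
\E_S\,\KL(\nu_S\|U)=\KL(\nu'\|U)+\mathrm{Ent}(S)\le O(L)+nh_2(4\eta_0).
\]
By Markov's inequality we can fix $S$ such that
\[
n-|S|\le12\eta_0n\qquad\text{and}\qquad H:=\KL(\nu_S\|U)\le O(L)+3nh_2(4\eta_0).
\]
Let $\Sigma$ be the covariance matrix of $\nu_S$, and let $X_S=\sum_{j\in S}w_jw_j^T$. For $j\in S$ we have $|a_j|\le1$ almost surely under $\nu_S$. Hence $\tr(\Sigma X_S)\le n$.

Apply the transport property to $\nu_S$ with $\eta=1/(8\kappa)$. On a subspace $E_0$ of codimension at most $64\kappa^3H$, we get $\E(b\cdot(x-z))^2\le|b|^2/(4\kappa)$. The variance of $b\cdot z$ is at least $|b|^2/\kappa$. By the triangle inequality for standard deviations, $b^T\Sigma b\ge|b|^2/(4\kappa)$ on $E_0$.

Let $E_1$ be the span of the eigenvectors of $X_S$ with eigenvalue at least $R_0^2$. Then
\[
n\ge\tr(\Sigma X_S)\ge\frac{R_0^2}{4\kappa}\dim(E_0\cap E_1)\ge\frac{R_0^2}{4\kappa}\big(\dim E_1-64\kappa^3H\big).
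\]
The matrix $X-X_S$ has rank at most $12\eta_0n$. So the number of eigenvalues of $X$ that are at least $R_0^2$ is at most
\[
\frac{4\kappa n}{R_0^2}+192\kappa^3nh_2(4\eta_0)+12\eta_0n+O(L).
\]
This is at most $n/4$ if $R_0^2=64\kappa$, $\eta_0$ is small, and $n/L$ is large.
\end{proof}

\begin{lemma}[locating a flat function]\label{lem:flat}
Given a region $\nu'$, we can compute in polynomial time a short list of small subspaces $Z\supset Y_0$ with the following property. If $a$ is $\eta_0$-flat on $\nu'$, then w.h.p. $\dist(a,Z)\le R_1$ for some $Z$ in the list. Here $R_1$ is a constant.
\end{lemma}

\begin{proof}
Take $n=O(L)$ as in lemma \ref{lem:count}. The algorithm maintains $4\eta_0$-flat functions $a_1,\ldots,a_n$ with gradients $w_j$, all initially zero. In each round it lists
\[
Z=Y_0+\mathrm{span}(w_1,\ldots,w_n)
\]
and searches for a $4\eta_0$-flat function at distance at least $4R_0$ from $Z$. If it finds one, it exchanges it for one of the $a_j$. Otherwise it stops.

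{\em There are polynomially many rounds.} Let $G=I+X/(4R_0^2)$ and $\ell_j=w_j^TG^{-1}w_j/(4R_0^2)$. The matrix $X$ has rank at most $n$, so lemma \ref{lem:count} gives
\[
\sum_j\ell_j=\tr(I-G^{-1})\le n/4+n/5 .
\]
The algorithm discards an $a_j$ with $\ell_j\le1/2$. This multiplies $\det G$ by $1-\ell_j\ge1/2$. The resulting matrix acts as the identity on $Z^\perp$. So inserting the new function multiplies the determinant by at least $1+(4R_0)^2/(4R_0^2)=5$. Thus each exchange at least doubles $\det G$. Since $1\le\det G\le(1+nM^2)^n$, there are $\poly(d,L)$ exchanges.

{\em The search succeeds whenever $\dist(a,Z)>R_1$.} Scale $a$ down to a function $\bar a$ with $\dist(\bar a,Z)=R_1$. It is still $\eta_0$-flat. Lemma \ref{lem:zoom}, with $\beta=1/2$ and $R=R_1$, lists a subspace $Y'\supset Z$ such that
\[
\bar a=a_0+b\cdot x,\qquad\nabla a_0\in Y',\qquad b\perp Y',\qquad|b|\le C_{1/2}.
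\]
By (\ref{eq:region}) there is a constant $K\ge1$, {\em independent of $R_1$}, with $\nu'(|a_0|>K)\le2\eta_0$. We choose
\[
R_1=C_{1/2}+8R_0(K+1).
\]
Then $\dist(a_0,Z)\ge8R_0(K+1)$. Take a $\frac12$-net of the unit sphere of $Y'\cap Z^\perp$, which has polynomial size. Some vector $v$ in the net satisfies $v\cdot\nabla a_0\ge4R_0(K+1)$. Apply lemma \ref{lem:net} to
\[
{\cal K}=\{w\in Y':v\cdot w\ge4R_0(K+1)\}
\]
with parameters $K+2,1,\eta_0$. It lists $a'$ with $\nu'(|a'|>K+1)\le3\eta_0$. So $a'/(K+1)$ is $3\eta_0$-flat. Like every candidate produced in this way, it is at distance at least $4R_0$ from $Z$.

The algorithm tries all $Y'$, $v$ and $a'$. It estimates the flatness of every candidate to within $\eta_0/2$, and accepts a candidate whose estimate is at most $3.5\eta_0$. W.h.p. an accepted candidate is $4\eta_0$-flat, and some candidate is accepted if $\dist(a,Z)>R_1$. A union bound over the rounds shows that when the algorithm stops, w.h.p. $\dist(a,Z)\le R_1$.
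\end{proof}

\subsection{The recursion: proof of theorem \ref{thm:offsets}}\label{sec:offsets}

We may assume that $\beta<1$. Put
\[
T=\left\lceil\tfrac2{\eta_0}\ln\tfrac2\beta\right\rceil,\qquad\eta_1=\min\left(\tfrac\beta{4T},\tfrac{\eta_0}2\right).
\]
The algorithm builds a tree of depth $T$. A node consists of an intersection of slabs $B\subset\R^d$ and a labeling $\chi:\R^d\setminus B\to\{\pm1\}$. At the root, $B=\R^d$. Call a node at depth $t$ {\em correct} for the halfspace $f$ if
\[
\nu(B)\le(1-\eta_0/2)^t\qquad\text{and}\qquad\nu\big(x\notin B,\ \chi(x)\ne f(x)\big)\le t\eta_1 .
\]
The root is correct. We show that w.h.p. a correct node either outputs a suitable offset or has a correct child. The algorithm does not know $f$, so at each node it carries out all the cases below, for all members of all lists. The depth is constant, so the total time and output are polynomial.

Consider a correct node. The labeling $\chi$ errs on a set of measure at most $\beta/4$. If $\nu(B)\le\beta/2$, output the offset that equals $\chi$ outside $B$ and $0$ on $B$. It works with $b=0$. This case always applies at depth $T$.

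Otherwise $\nu'=\nu|_B$ is a region. Write $f=\sign(a)$, with $a$ given by the resolution property. Let $s$ be the least number with $\nu'(|a|>s)\le\eta_0$. Then $\nu(|a|\le s)\ge\beta/4$, and so $U(|a|\le s)\ge(\sigma\beta/4)^q$. By resolution, $s>0$ and $|\nabla a|/s\le2^{\kappa d^2}e^{O(L)}$. Hence $a/s$ and its constant multiples respect the bound $M$. Replace $a$ by $a/s$, so that
\begin{equation}\label{eq:quantile}
\nu'(|a|>1)\le\eta_0\le\nu'(|a|\ge1).
\end{equation}
Lemma \ref{lem:flat} lists a subspace $Z$ with $\dist(a,Z)\le R_1$. Using (\ref{eq:region}), choose a constant $0<\tau<1$ so small that
\begin{equation}\label{eq:tau}
\nu'(|b\cdot x|>1/8)\le\eta_1/2\quad\text{whenever }b\perp Y_0\text{ and }|b|\le\tau C_{\beta/8}.
\end{equation}

{\bf Case 1: $\nu'(|a|\le\tau)\le\beta/8$.} Write $a=a_0+b\cdot x$ with $\nabla a_0\in Z$, $b\perp Z$ and $|b|\le R_1$. By (\ref{eq:Y0}) there is a constant $K$ with $\nu(|b\cdot x|>K)\le\beta/8$. Lemma \ref{lem:net}, applied to $Z$ with parameters $K+1,\tau/2,\beta/8$, lists an approximation $a'$ of $a_0$. Define
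\[
g_0(x)=\begin{cases}[a'(x)]_{K+1}&x\in B\\(K+1)\chi(x)&x\notin B\end{cases}
\]
and output $g=2g_0/\tau$.

Suppose that $|b\cdot x|\le K$. If $x\notin B$ and $\chi(x)=f(x)$, then $f\cdot(g_0+b\cdot x)\ge1$. If $x\in B$ and $|a(x)|>\tau$, then $f\cdot([a_0]_{K+1}+b\cdot x)\ge\tau$. Indeed, the left side equals $|a|$ when $a_0$ is not clipped, and is at least $1$ when it is. If moreover $|[a']_{K+1}-[a_0]_{K+1}|\le\tau/2$ at $x$, we get $f\cdot(g_0+b\cdot x)\ge\tau/2$. The excluded points have total measure at most $\beta/4+3\beta/8<\beta$. So $g$ and the vector $2b/\tau$ satisfy the theorem.

{\bf Case 2: $\nu'(|a|\le\tau)>\beta/8$.} Apply lemma \ref{lem:zoom} to $a/\tau$ and $Z$, with $R=R_1/\tau$. It lists a subspace $Y'$ with $\dist(a,Y')\le\tau C_{\beta/8}$. Write $a=a_0+b\cdot x$ with $\nabla a_0\in Y'$ and $b\perp Y'$. Lemma \ref{lem:net}, applied to $Y'$ with parameters $1,1/8,\eta_1/2$, lists an approximation $a'$ of $a_0$. By (\ref{eq:tau}), outside a set of $\nu'$-measure $\eta_1$ we have
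\begin{equation}\label{eq:close}
|[a']_1-[a]_1|\le1/4 .
\end{equation}
Create a child with $B'=B\cap\{|a'|\le1/2\}$, and extend $\chi$ by $\sign(a')$ on $B\setminus B'$.

Where (\ref{eq:close}) holds, the new labels agree with $f$. So the error of $\chi$ grows by at most $\eta_1$. Also, a point that satisfies (\ref{eq:close}) and $|a|\ge1$ lies outside $B'$. By (\ref{eq:quantile}),
\[
\nu'(B')\le1-\eta_0+\eta_1\le1-\eta_0/2 .
\]
Hence the child is correct.

Only a constant number of subroutine calls lie on the path of correct nodes, so w.h.p. all of them succeed. The path ends, at depth at most $T$, with an offset for $f$. \qed

\begin{thebibliography}{99}\small
\bibitem{APS} J. Alman, S. Patel and R. Servedio. Learning functions of halfspaces. arXiv:2603.08700, 2026.
\bibitem{ABL} P. Awasthi, M.-F. Balcan and P. Long. The power of localization for efficiently learning linear separators with noise. STOC, 2014.
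\bibitem{AK} B. Awerbuch and R. Kleinberg. Online linear optimization and adaptive routing. J. Comput. Syst. Sci., 2008.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. {\em Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BB} R. Bauerschmidt and T. Bodineau. A very simple proof of the LSI for high temperature spin systems. J. Funct. Anal., 2019.
\bibitem{BEHW} A. Blumer, A. Ehrenfeucht, D. Haussler and M. Warmuth. Learnability and the Vapnik--Chervonenkis dimension. J. ACM, 1989.
\bibitem{CGMV} G. Chandrasekaran, J. Gaitonde, A. Moitra and A. Vasilyan. Low-degree learning from localization schemes. arXiv:2604.06109, 2026.
\bibitem{CKSV} G. Chandrasekaran, A. Klivans, K. Stavropoulos and A. Vasilyan. A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. arXiv:2511.07244, 2025.
\bibitem{Chang} M.-C. Chang. A polynomial bound in Freiman's theorem. Duke Math. J., 2002.
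\bibitem{Dan15} A. Daniely. A PTAS for agnostically learning halfspaces. COLT, 2015.
\bibitem{Dan16} A. Daniely. Complexity theoretic limitations on learning halfspaces. STOC, 2016.
\bibitem{DIKM} I. Diakonikolas, G. Iakovidis, D. Kane and M. Ma. Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264, 2026.
\bibitem{DKKTZ} I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos and N. Zarifis. Agnostic proper learning of halfspaces under Gaussian marginals. COLT, 2021.
\bibitem{DKM} I. Diakonikolas, D. Kane and M. Ma. Robust learning of multi-index models under logconcave distributions via weak partial learners. FOCS, 2026. arXiv:2610.41961.
\bibitem{DKPZ} I. Diakonikolas, D. Kane, T. Pittas and N. Zarifis. The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. COLT, 2021.
\bibitem{DKR} I. Diakonikolas, D. Kane and L. Ren. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. ICML, 2023.
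\bibitem{DKS} I. Diakonikolas, D. Kane and A. Stewart. Learning geometric concepts with nasty noise. STOC, 2018.
\bibitem{KK} A. Kalai and V. Kanade. Potential-based agnostic boosting. NIPS, 2009.
\bibitem{KKMS} A. Kalai, A. Klivans, Y. Mansour and R. Servedio. Agnostically learning halfspaces. FOCS, 2005.
\bibitem{KOS} A. Klivans, R. O'Donnell and R. Servedio. Learning intersections and thresholds of halfspaces. FOCS, 2002.
\bibitem{KL} P. Kothari and R. Livni. Improper learning by refuting. ITCS, 2018.
\bibitem{Marton} K. Marton. A measure concentration inequality for contracting Markov chains. Geom. Funct. Anal., 1996.
\bibitem{MN} O. Mula and A. Nouy. Moment-SoS methods for optimal transport problems. arXiv:2211.10742, 2022.
\bibitem{Muroga} S. Muroga. {\em Threshold Logic and Its Applications}. Wiley, 1971.
\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. J. Funct. Anal., 2000.
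\bibitem{Ser} R. Servedio. Every linear threshold function has a low-weight approximator. Comput. Complexity, 2007.
\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. Geom. Funct. Anal., 1996.
\bibitem{Tie} S. Tiegel. Hardness of agnostically learning halfspaces from worst-case lattice problems. COLT, 2023.
\bibitem{Vad} S. Vadhan. On learning vs. refutation. COLT, 2017.
\bibitem{Zheng} Z. Zheng. Proper agnostic learning of affine halfspaces under log-concave marginals. arXiv:2611.04344, 2026.
\end{thebibliography}

\end{document}
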